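\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\e{\mathbf{e}}
\def\T{\mathsf{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\va{\mathbf{a}}
\def\vu{\mathbf{u}}
\def\vv{\mathbf{v}}
\def\vw{\mathbf{w}}
\def\vy{\mathbf{y}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Weyl sums with one typical coefficient]{Hybrid Mean Value Theorems with One Typical Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Weyl sums in which one coefficient is typical and the others are chosen in the worst possible way. For weights with $\sum|a_n|^2\le 1$ and $T\ge N^{1/3+\delta}$, we show that the set of $x$ with
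$$
\sup_{y}\left|\sum_{n=1}^N a_n\exp\left(2\pi i(xn+yn^2)\right)\right|\ge T
$$
is covered by $N^{2+o(1)}T^{-4}$ intervals of length $1/N$. This is optimal. Consequently, for $1/3<s\le 1/2$, the supremum of the Hausdorff dimensions of the divergence sets for the Schr\"odinger equation on the circle with data in $H^s$ is exactly $2-4s$, as conjectured by Eceizabarrena and Luc\`a.

For unweighted sums of degree $d$ we obtain the bound $N^{1-1/d+o(1)}$ for almost every leading coefficient, uniformly in all other coefficients, and the sharp hybrid mean value theorem for all moments $\rho\ge d^2$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\T_\nu=(\R/\Z)^\nu$ and $\e(z)=\exp(2\pi iz)$. To $\vu\in\T_d$ we attach the polynomial $P_\vu(X)=u_1X+\ldots+u_dX^d$ and the \emph{Weyl sum}
$$
S_d(\vu;N)=\sum_{n=1}^N\e(P_\vu(n)).
$$
The average size of these sums is described by the \emph{Vinogradov mean value theorem} of Bourgain, Demeter and Guth~\cite{BDG} and Wooley~\cite{Wool2}:
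\begin{equation}
\label{eq:MVT}
\int_{\T_d}|S_d(\vu;N)|^{2s(d)}d\vu\le N^{s(d)+o(1)},\qquad s(d)=\frac{d(d+1)}{2}.
\end{equation}

Individual sums are much less well understood. Wooley~\cite{Wool3} therefore studied bounds which hold for \emph{almost all} values of some coefficients and \emph{all} values of the others. Chen and Shparlinski~\cite{ChSh1} sharpened these bounds, and in~\cite{ChSh2} they introduced the corresponding \emph{hybrid mean values}, in which one maximises a weighted sum over $d-k$ coefficients and integrates over the remaining $k$. If the degrees of the latter add up to $\tau$, then~\cite[Theorem~2.1]{ChSh2} bounds the $L^\rho$-norm of this maximal function by
$$
N^{1-\tau/(2s(d)+d-k)+o(1)},\qquad \rho\le 2s(d)+d-k .
$$
For later developments we refer to~\cite{Bak,BCS,Barr,CMYZ}.

The method of~\cite{ChSh1,ChSh2,Wool3} uses~\eqref{eq:MVT} to count the small boxes on which a sum is large, and then treats the projections of these boxes as if they were disjoint. To find the true size of the hybrid mean values one has to understand how the projections overlap. We do this in two extreme cases with $k=1$.

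In the first case $d=2$, the typical coefficient is the linear one, and the weights $\va=(a_n)_{n=1}^N$ are arbitrary. We put
$$
G_\va(x,y)=\sum_{n=1}^Na_n\e(xn+yn^2),\qquad \sum_{n=1}^N|a_n|^2\le 1,
$$
and
$$
\cE_\va(T)=\Bigl\{x\in\T_1:~\sup_{y\in\T_1}|G_\va(x,y)|\ge T\Bigr\}.
$$
The weighted form of~\eqref{eq:MVT}, which is Bourgain's Strichartz estimate~\cite{Bourg}, shows that $\cE_\va(T)$ is covered by $N^{3+o(1)}T^{-6}$ intervals of length $1/N$. The expected number is $N^{2+o(1)}T^{-4}$. For constant weights this is known from the work of Barron~\cite{Barr} and Baker~\cite{Bak}. For general weights Demeter~\cite{Dem} has obtained sharp level set estimates when $T$ is large, and we are not aware of any such result below $T=N^{7/20}$.

This case is \emph{Carleson's convergence problem} for the Schr\"odinger equation on the circle. Moyua and Vega~\cite{MoVe} proved almost everywhere convergence for data in $H^s$ with $s>1/3$. Eceizabarrena and Luc\`a~\cite{EcLu} showed that the extremal Hausdorff dimension of the divergence set then lies between $2-4s$ and $3-6s$, and conjectured that the lower bound is the truth. On tori of dimension at least two, the bounds coming from Strichartz estimates have recently turned out to be sharp, see Cen, Gao and Zhang~\cite{CGZ} and Gottlieb Fenves and Tan~\cite{GFT}. We show that the circle behaves differently: the conjecture holds for every $s\in(1/3,1/2]$.

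In the second case $d$ is arbitrary, the sum is unweighted, and the typical coefficient is the leading one. This case governs Weyl sums over arbitrarily placed short intervals. Counting boxes gives the bound $N^{1-1/(d+1)+o(1)}$ almost everywhere, see~\cite{ChSh1}. For $d=3$ this is no better than Weyl's exponent $3/4$. We obtain the exponent $1-1/d$, and thus $2/3$ for cubic sums.

We do not settle either case completely. Our quadratic bound is expected to hold for all $T\ge N^{1/4}$, and the expected exponent in the second case is $1/2$.

\section{Hybrid mean value theorems}

\subsection{Notation and conventions}
We write $U\ll V$ or $U=O(V)$ if $|U|\le cV$ with a constant $c$ depending at most on the fixed parameters, such as $d$, $\delta$ and $\rho$. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in the weights and in the levels $T$ and $K$. The distance from $\theta$ to the nearest integer is $\|\theta\|$, and $\dim$ denotes Hausdorff dimension. A subset of $\T_1$ is \emph{$\eta$-separated} if $\|x-x'\|\ge\eta$ for any two of its distinct elements.

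\subsection{Main results}
We begin with quadratic sums.

\begin{theorem}
\label{thm:level}
Fix $\delta>0$. If $\sum_{n=1}^N|a_n|^2\le 1$ and $T\ge N^{1/3+\delta}$, then $\cE_\va(T)$ can be covered by at most
$$
N^{2+o(1)}T^{-4}
$$
intervals of length $1/N$.
\end{theorem}

This is optimal throughout the range. Indeed, let $N^{1/2}\le H\le N$ be an integer, and take $a_n=H^{-1/2}$ for $N-H<n\le N$ and $a_n=0$ otherwise. Then $|G_\va(-2Ny,y)|\ge H^{1/2}/2$ whenever $|y|\le H^{-2}/10$. So for $T=H^{1/2}/2$ the measure of $\cE_\va(T)$ is $\gg NT^{-4}$.

Theorem~\ref{thm:level} gives a sharp hybrid mean value theorem for all measures of dimension at most $2/3$.

\begin{cor}
\label{cor:fractal}
Let $0<\alpha\le 2/3$, and let $\mu$ be a probability measure on $\T_1$ with $\mu(I)\ll|I|^\alpha$ for all intervals $I$. If $\sum_{n=1}^N|a_n|^2\le1$, then
$$
\int_{\T_1}\sup_{y\in\T_1}|G_\va(x,y)|^4d\mu(x)\le N^{2-\alpha+o(1)}.
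$$
\end{cor}

To see that the exponent cannot be lowered, take $a_n=N^{-1/2}$ and a measure giving mass $N^{-\alpha}$ to $[0,1/(10N)]$.

For $f$ in the Sobolev space $H^s(\T_1)$, the solution of the Schr\"odinger equation is, after rescaling time,
\begin{equation}
\label{eq:solution}
u_f(x,t)=\lim_{N\to\infty}\sum_{|n|\le N}\widehat f(n)\e(xn+tn^2).
\end{equation}
Let $\mathcal D(f)$ be the set of $x$ at which it is not true that $u_f(x,t)$ is defined for all small $|t|$ and tends to $u_f(x,0)$ as $t\to0$.

\begin{cor}
\label{cor:dim}
For $1/3<s\le1/2$ we have
$$
\sup_{f\in H^s(\T_1)}\dim\mathcal D(f)=2-4s.
$$
Moreover, for each $f\in H^s(\T_1)$ the limit~\eqref{eq:solution} is uniform in $t$ for all $x$ outside a set of dimension at most $2-4s$.
\end{cor}

We now turn to sums with a typical leading coefficient. For $x\in\T_1$ and $\vy\in\T_{d-1}$ we write $(\vy,x)$ for the vector $(y_1,\ldots,y_{d-1},x)\in\T_d$.

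\begin{theorem}
\label{thm:leading}
For any $d\ge2$ and $\rho>0$ we have
$$
\int_0^1\sup_{\vy\in\T_{d-1}}|S_d((\vy,x);N)|^\rho dx\le N^{(1-1/d)\rho+o(1)}+N^{\rho-d+o(1)}.
$$
\end{theorem}

A neighbourhood of $x=0$ contributes $\gg N^{\rho-d}$, so the bound is sharp for $\rho\ge d^2$. In~\cite{BCS} the sharp bound is obtained for $\rho\ge d^2+2d-1$, for $\rho\ge12$ when $d=3$, and for all $\rho$ when $d=2$.

\begin{cor}
\label{cor:ae}
Let $d\ge2$ and $0<\theta<1/d$. The set of $x\in\T_1$ such that
$$
\sup_{\vy\in\T_{d-1}}|S_d((\vy,x);N)|\ge N^{1-\theta}
$$
for infinitely many $N$ has dimension at most $d\theta$. In particular, for almost all $x$ this supremum is at most $N^{1-1/d+o(1)}$.
\end{cor}

Translating the interval of summation does not change the leading coefficient. Hence Theorem~\ref{thm:leading} also lowers the exponent $1-d/(d^2+2d-1)$ of~\cite[Corollary~2.2]{ChSh2} on short sums to $1-1/d$, for $\rho\le d^2$.

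Our last result on exponential sums concerns mixed mean values, in the spirit of a question in~\cite[Section~6.2]{ChSh2}. It gives exact square root cancellation with the supremum over the linear coefficient inside all integrations but one.

\begin{theorem}
\label{thm:mixed}
For any $d\ge3$ we have
$$
\int_{\T_{d-2}}\sup_{u_1\in\T_1}\left(\int_0^1|S_d(\vu;N)|^{s(d)}du_d\right)du_2\ldots du_{d-1}\le N^{s(d)/2+o(1)}.
$$
\end{theorem}

By H\"older's inequality the left hand side is at least $N^{s(d)/2}$.

\subsection{Hybrid mean value theorems for discrepancy}
Let $D_d(\vu;N)$ be the unnormalised discrepancy of the fractional parts $\{P_\vu(n)\}$, $n=1,\ldots,N$. That is, $D_d(\vu;N)$ is the supremum of
$$
\bigl|\#\{1\le n\le N:~\{P_\vu(n)\}\in I\}-N|I|\bigr|
$$
over all intervals $I\subseteq[0,1)$.

\begin{cor}
\label{cor:discr}
For $d\ge2$ and $1\le\rho\le d^2$ we have
$$
\int_0^1\sup_{\vy\in\T_{d-1}}D_d((\vy,x);N)^\rho dx\le N^{(1-1/d)\rho+o(1)}.
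$$
\end{cor}

\section{Preliminaries}

\subsection{Counting close pairs}
For real $L\ge2$ we put
$$
\Delta_L(\theta)=\max\{0,1-L\|\theta\|\},\qquad \omega(u)=\left(\frac{\sin\pi u}{\pi u}\right)^2,
$$
with $\omega(0)=1$. Thus $0\le\omega(u)\le\min\{1,u^{-2}\}$, and $\omega(u)\gg1$ for $|u|\le1/2$. We have the Fourier expansion
\begin{equation}
\label{eq:Fejer}
L\Delta_L(\theta)=\sum_{m\in\Z}\omega(m/L)\e(m\theta).
\end{equation}
Averaging it over the translates by $b/p$, for an integer $p\ge1$, gives
\begin{equation}
\label{eq:Fejer-p}
\sum_{m\in\Z}\omega(pm/L)\e(pm\theta)=\frac Lp\sum_{b=0}^{p-1}\Delta_L(\theta-b/p).
\end{equation}

The next lemma is a form of the divisor argument of Br\"udern~\cite{Brud} and Bourgain~\cite{Bourg}.

\begin{lemma}
\label{lem:pairs}
Let $x_1,\ldots,x_M\in\T_1$ be $1/N$-separated, and let $A,B\ge1$ satisfy $AB=N$. Then
$$
4A\sum_{1\le h\le B}\sum_{i,j=1}^M\Delta_{4A}(h(x_i-x_j))\le BM^2+MN^{1+o(1)}.
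$$
\end{lemma}

\begin{proof}
Put $Z(n)=\sum_{i=1}^M\e(nx_i)$. By~\eqref{eq:Fejer} the left hand side equals
$$
\sum_{1\le h\le B}\sum_{m\in\Z}\omega\left(\frac m{4A}\right)|Z(mh)|^2 .
$$
The terms with $m=0$ contribute at most $BM^2$. We collect the others according to $n=mh$. Since $|m|/(4A)\ge|n|/(4N)$, the divisor bound shows that for any $\varepsilon\in(0,1/2)$ they contribute
$$
\ll_\varepsilon\sum_{n\ne0}|n|^\varepsilon\min\{1,(N/n)^2\}|Z(n)|^2.
$$
By the dual form of the large sieve inequality~\cite[Theorem~7.7]{IwKow}, the sum of $|Z(n)|^2$ over any $N$ consecutive integers is at most $2NM$. Splitting $\Z$ into such blocks, we bound the last expression by $O_\varepsilon(MN^{1+\varepsilon})$.
\end{proof}

\subsection{Maximal sums and shifts}
We define
$$
S^*(\vu)=\max_{I\subseteq[1,2N]}\left|\sum_{n\in I}\e(P_\vu(n))\right|,
$$
where $I$ runs over intervals.

\begin{lemma}
\label{lem:max}
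We have
\begin{equation}
\label{eq:maxMVT}
\int_{\T_d}S^*(\vu)^{2s(d)}d\vu\le N^{s(d)+o(1)}.
\end{equation}
Moreover, if $\|u_j-v_j\|\le N^{-j}$ for $j=1,\ldots,d$, then $S^*(\vu)\ll S^*(\vv)$.
\end{lemma}

\begin{proof}
Detecting the condition $n\in I$ by orthogonality, we find
$$
S^*(\vu)\le\int_0^1|S_d((u_1+\beta,u_2,\ldots,u_d);2N)|\min\{2N,\|\beta\|^{-1}\}d\beta.
$$
Now~\eqref{eq:maxMVT} follows from Minkowski's inequality and~\eqref{eq:MVT}.

For the second claim, choose real representatives with $|u_j-v_j|\le N^{-j}$. The function $\e(P_\vu(X)-P_\vv(X))$ has total variation $O(1)$ on $[1,2N]$, and partial summation completes the proof.
\end{proof}

For $h\in\Z$, let $U_h\vu$ be the coefficient vector of $P_\vu(X-h)-P_\vu(-h)$. The map $U_h$ is given by a unipotent integer matrix, so it is a measure preserving automorphism of $\T_d$. It fixes the vectors $(\beta,0,\ldots,0)$, and the last two coordinates of $U_h\vu$ are
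\begin{equation}
\label{eq:top}
(U_h\vu)_{d-1}=u_{d-1}-dhu_d,\qquad (U_h\vu)_d=u_d.
\end{equation}
For any interval $I\subseteq[1,N]$, a change of the summation variable gives
\begin{equation}
\label{eq:shift}
\left|\sum_{n\in I}\e(P_\vu(n))\right|\le S^*(U_h\vu),\qquad h=1,\ldots,N.
\end{equation}
Such shifts go back to Vinogradov's method. They have been used inside mean values by Wooley~\cite{Wool1} and by Oh and Yeon~\cite{OhYe}; see also~\cite{Wool4}.

\section{Proofs of the Results for Quadratic Sums}

\subsection{Proof of Theorem~\ref{thm:level}}
The argument combines van der Corput's inequality for differences divisible by a given modulus with the Hal\'asz--Montgomery use of duality. The modulus is a prime almost as large as $T^2$, and the saving comes from averaging over this prime.

We may assume that $\delta<1/6$ and that $N$ is large. Let $x_1,\ldots,x_M$ be a maximal $1/N$-separated subset of $\cE_\va(T)$. Then $\cE_\va(T)$ is covered by $2M$ intervals of length $1/N$, so it suffices to bound $M$. Choose real $y_1,\ldots,y_M$ with $|G_\va(x_i,y_i)|\ge T$. We put
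$$
A=N^{2/3+\delta},\qquad B=N/A,\qquad L=16AN,
$$
and denote by $\cP$ the set of primes in $(A,2A]$. Note that $1\le B<A$, that $A^2>N$, and that $T^2\ge4A$.

\smallskip
\emph{Step 1: differences divisible by $p$.}
For $p\in\cP$, orthogonality gives
$$
\frac1p\sum_{b=0}^{p-1}|G_\va(x+b/p,y)|^2=\sum_{n=1}^N|a_n|^2+2\operatorname{Re}F_p(x,y),
$$
where
$$
F_p(x,y)=\sum_{\substack{1\le n'<n\le N\\ p\mid n-n'}}a_n\overline{a_{n'}}\,\e\bigl((n-n')(x+(n+n')y)\bigr).
$$
Keeping only the term $b=0$, we see that
\begin{equation}
\label{eq:positive}
\operatorname{Re}F_p(x_i,y_i)\ge\frac{T^2}{4A}-\frac12\ge\frac{T^2}{8A},\qquad i=1,\ldots,M.
\end{equation}
Define
$$
E(k,m)=\sum_{i=1}^M\e(k(x_i+my_i)).
$$
Summing~\eqref{eq:positive} over $i$ and $p$, we obtain
$$
\frac{MT^2}{\log N}\ll\sum_{p\in\cP}\ \sum_{\substack{1\le n'<n\le N\\ p\mid n-n'}}|a_n||a_{n'}|\,|E(n-n',n+n')|.
$$
Since $A^2>N$, each pair $(n,n')$ occurs for at most one $p$. Write $n-n'=ph$ and $n+n'=m$, so that $1\le h\le B$ and $1\le m\le2N$. The triple $(p,h,m)$ determines $(n,n')$. Hence the Cauchy inequality and $\sum|a_n|^2\le 1$ yield
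\begin{equation}
\label{eq:CS}
M^2T^4\ll W(\log N)^2,\qquad W=\sum_{p\in\cP}\sum_{1\le h\le B}\sum_{m=1}^{2N}|E(ph,m)|^2.
\end{equation}

\smallskip
\emph{Step 2: splitting $W$.}
In the sum $W$ we have $pm/L\le1/4$. We may therefore insert the weight $\omega(pm/L)$ and extend the summation to all $m\in\Z$. Put $\xi_{ij}=x_i-x_j$ and $\tau_{ij}=y_i-y_j$. Expanding the square and using~\eqref{eq:Fejer-p} with $\theta=h\tau_{ij}$, we derive
$$
W\ll\sum_{p\in\cP}\frac Lp\sum_{1\le h\le B}\sum_{i,j=1}^M\e(ph\xi_{ij})\sum_{b=0}^{p-1}\Delta_L(h\tau_{ij}-b/p)=W_0+W_1.
$$
Here $W_0$ collects the terms with $b=0$, and $W_1$ those with $b\ne0$. We note that $L/p\le16N$.

\smallskip
\emph{Step 3: the terms with $b=0$.}
For any integers $k$ and $h$, by~\eqref{eq:Fejer},
\begin{align*}
Q(k,h)&=\sum_{i,j=1}^M\e(kh\xi_{ij})\Delta_L(h\tau_{ij})\\
&=\frac1L\sum_{m\in\Z}\omega(m/L)\left|\sum_{i=1}^M\e(khx_i+mhy_i)\right|^2\ge0.
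\end{align*}
This positivity allows us to replace the primes $p\in\cP$ by all integers $k$, weighted by $\omega(k/(4A))$. Using~\eqref{eq:Fejer} once more, we get
\begin{align*}
0\le W_0&\ll N\sum_{1\le h\le B}\sum_{k\in\Z}\omega\left(\frac k{4A}\right)Q(k,h)\\
&=4AN\sum_{1\le h\le B}\sum_{i,j=1}^M\Delta_{4A}(h\xi_{ij})\Delta_L(h\tau_{ij}).
\end{align*}
Since $\Delta_L\le1$, Lemma~\ref{lem:pairs} now gives
\begin{equation}
\label{eq:W0}
W_0\ll NBM^2+MN^{2+o(1)}.
\end{equation}

\smallskip
\emph{Step 4: the terms with $b\ne0$.}
Fix $i$ and $j$, and write $\tau=\tau_{ij}$. A triple $(p,h,b)$ contributes to $W_1$ only if there is an integer $c\equiv b\pmod p$ with
$$
|h\tau-c/p|<1/L.
$$
In particular, $p\nmid c$. Suppose that $(p',h',c')$ is another such solution. Then
$$
|cp'h'-c'ph|=pp'\left|h'\left(\frac cp-h\tau\right)-h\left(\frac{c'}{p'}-h'\tau\right)\right|\le\frac{8A^2B}{L}=\frac12,
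$$
so $cp'h'=c'ph$. As $p\nmid c$ and $h'\le B<p$, this forces $p=p'$.

Thus each pair $(i,j)$ contributes for at most one prime $p$. For this prime and each $h$ there is at most one value of $b$, because $1/p>2/L$. Therefore
\begin{equation}
\label{eq:W1}
|W_1|\le16NBM^2.
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
Combining~\eqref{eq:CS}, \eqref{eq:W0} and~\eqref{eq:W1}, we arrive at
\begin{equation}
\label{eq:final}
M^2T^4\le MN^{2+o(1)}+M^2BN^{1+o(1)}.
\end{equation}
Here $BN=N^{4/3-\delta}$, while $T^4\ge N^{4/3+4\delta}$. So for large $N$ the last term is absorbed by the left hand side, and $M\le N^{2+o(1)}T^{-4}$. \qed

\subsection{Proof of Corollary~\ref{cor:fractal}}
Fix $\delta>0$ and put $T_0=N^{1/2-\alpha/4+\delta}$. Since $\alpha\le2/3$, we have $T_0\ge N^{1/3+\delta}$. For $T\ge T_0$, Theorem~\ref{thm:level} gives
$$
\mu(\cE_\va(T))\le N^{2-\alpha+o(1)}T^{-4}.
$$
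As $|G_\va|\le N^{1/2}$, a dyadic decomposition bounds the integral by $T_0^4+N^{2-\alpha+o(1)}$. Since $\delta$ is arbitrary, the result follows. \qed

\subsection{Proof of Corollary~\ref{cor:dim}}
Eceizabarrena and Luc\`a~\cite{EcLu} prove that for $0<\alpha\le1$ and $s<(2-\alpha)/4$ there is $f\in H^s(\T_1)$ whose solution diverges as $t\to0$ on a set of positive $\alpha$-dimensional Hausdorff measure. Hence the supremum is at least $2-4s$.

For the upper bound it suffices to prove the last assertion of the corollary, since a uniform limit of continuous functions of $t$ is continuous. Replacing $x$ by $-x$, we see that it is enough to treat the frequencies $n\ge2$.

Fix $f\in H^s(\T_1)$ and $\eta>0$ with $s-\eta>1/3$. Let $N=2^k$, and let $I$ run over the dyadic subintervals of $(N/2,N]$ of length at least one. Put
$$
\sigma_I^2=\sum_{n\in I}|\widehat f(n)|^2,\qquad
\cE_I=\left\{x:~\sup_t\left|\sum_{n\in I}\widehat f(n)\e(xn+tn^2)\right|\ge N^{-\eta}\right\}.
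$$
We have $\sigma_I\ll_f N^{-s}$, and $\cE_I$ is empty if $\sigma_I=0$. Otherwise, for large $N$, Theorem~\ref{thm:level} applies with $T=N^{-\eta}/\sigma_I$. It shows that $\cE_I$ is covered by $N^{2+4\eta+o(1)}\sigma_I^4$ intervals of length $1/N$.

The sum of $\sigma_I^4$ over the intervals $I$ of any given length is $O_f(N^{-4s})$. Hence the union $\mathcal F_k$ of all the sets $\cE_I$ is covered by $N^{2-4s+4\eta+o(1)}$ intervals of length $1/N$. It follows that
$$
\dim\Bigl(\limsup_{k\to\infty}\mathcal F_k\Bigr)\le2-4s+4\eta.
$$

Every initial segment of $(N/2,N]\cap\Z$ is a disjoint union of $O(k)$ of the sets $I\cap\Z$. So if $x\notin\mathcal F_k$, then all partial sums within this block are $O(k2^{-\eta k})$, uniformly in $t$. Thus the series converges uniformly in $t$ whenever $x\notin\limsup\mathcal F_k$. Letting $\eta\to0$ finishes the proof. \qed

\section{Proofs of the Results for Sums of Higher Degree}

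\subsection{Counting leading coefficients}
We work with the function
$$
\cS(x;N)=\sup_{\vy\in\T_{d-1}}\max_{I\subseteq[1,N]}\left|\sum_{n\in I}\e(P_{(\vy,x)}(n))\right|,
$$
which is nondecreasing in $N$. By~\eqref{eq:top} and~\eqref{eq:shift}, one large value produces about $N$ others with the same leading coefficient, unless this coefficient is close to a rational number with small denominator. The next lemma balances these two possibilities.

\begin{lemma}
\label{lem:count}
Let $d\ge2$ and $1\le K\le N^{1/d}$. Then the set
$$
\{x\in\T_1:~\cS(x;N)\ge N/K\}
$$
can be covered by $K^{d^2}N^{o(1)}$ intervals of length $N^{-d}$.
\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_M\in[0,1)$ be a maximal $N^{-d}$-separated subset of this set. It suffices to bound $M$. For each $i$, choose $\vu_i=(\vy_i,x_i)$ at which the supremum in $\cS(x_i;N)$ is attained, and put
$$
\nu_i=\#\{h\in\Z:~|h|<N,\ \|dhx_i\|<N^{1-d}/2\}.
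$$
This is an odd positive integer.

By greedy selection there is a set $\mathcal H_i\subseteq\{1,\ldots,N\}$ with at least $N/\nu_i$ elements such that $\|d(h-h')x_i\|\ge N^{1-d}/2$ for all distinct $h,h'\in\mathcal H_i$. By~\eqref{eq:top}, the boxes
$$
\{\vv\in\T_d:~\|v_j-(U_h\vu_i)_j\|<N^{-j}/4,\ j=1,\ldots,d\},
$$
with $i=1,\ldots,M$ and $h\in\mathcal H_i$, are pairwise disjoint. Each has measure $2^{-d}N^{-s(d)}$. By~\eqref{eq:shift} and Lemma~\ref{lem:max}, we have $S^*(\vv)\gg N/K$ on each of them. Hence~\eqref{eq:maxMVT} implies
\begin{equation}
\label{eq:weighted}
\sum_{i=1}^M\frac N{\nu_i}\le K^{d^2+d}N^{o(1)}.
\end{equation}
In particular, since $K^d\le N$, there are at most $K^{d^2}N^{o(1)}$ indices $i$ with $\nu_i=1$.

Now suppose that $\nu_i\ge3$. There are $\nu_i$ integer pairs $(h,\ell)$ with $|h|<N$ and $|dhx_i-\ell|<N^{1-d}/2$. Any two of them satisfy
$$
|h\ell'-h'\ell|<N^{2-d}\le1.
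$$
So all of them are multiples $k(q,a)$ of one primitive vector with $q\ge1$. At least one has $|k|\ge(\nu_i-1)/2\ge\nu_i/3$. Writing $H_i=N/\nu_i$, we conclude that
$$
q\le3H_i\qquad\text{and}\qquad\left|x_i-\frac a{dq}\right|\ll\frac{H_i}{qN^d}.
$$

Let $M(H)$ be the number of $i$ with $\nu_i\ge3$ and $H/2<H_i\le H$, where $1/2\le H\le N$. Since the $x_i$ are $N^{-d}$-separated,
$$
M(H)\ll\sum_{1\le q\le3H}q\,(1+H/q)\ll H^2.
$$
On the other hand, \eqref{eq:weighted} gives $M(H)\le H^{-1}K^{d^2+d}N^{o(1)}$. A weighted geometric mean of these two bounds yields
$$
M(H)\le K^{2(d^2+d)/3}N^{o(1)}\le K^{d^2}N^{o(1)},
$$
because $d\ge2$. Summing over $O(\log N)$ dyadic values of $H$ completes the proof.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:leading} and Corollary~\ref{cor:ae}}
The points with $\cS(x;N)\le2N^{1-1/d}$ contribute $O(N^{(1-1/d)\rho})$ to the integral of $\cS(x;N)^\rho$. Every other point satisfies $N/K\le\cS(x;N)<2N/K$ for some power of two $K\le N^{1/d}$. By Lemma~\ref{lem:count}, each such $K$ contributes at most
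$$
N^{\rho-d+o(1)}K^{d^2-\rho}.
$$
This is largest at $K=1$ or at $K=N^{1/d}$, which proves Theorem~\ref{thm:leading}.

For Corollary~\ref{cor:ae}, note that every $x$ in the exceptional set satisfies $\cS(x;2^k)\ge2^{k(1-\theta)-1}$ for infinitely many $k$. For large $k$, Lemma~\ref{lem:count} covers the solutions of this inequality by $2^{k(d^2\theta+o(1))}$ intervals of length $2^{-kd}$. So the dimension is at most $d\theta$. This is less than $1$, and hence the set is null. Letting $\theta\to1/d$ along a sequence gives the last assertion. \qed

\subsection{Proof of Theorem~\ref{thm:mixed}}
For $\vw=(u_2,\ldots,u_{d-1})$, let $z(\vw)\in[0,1)$ be the least value of $u_1$ at which the supremum is attained. The inner integral is continuous in $(u_1,\vw)$, so $z$ is a Borel function. Define $f(\vu)=N$ if $\|u_1-z(\vw)\|\le1/(2N)$, and $f(\vu)=0$ otherwise. Then $f$ does not depend on $u_d$, and
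$$
\int_{\T_d}f(\vu)d\vu=1,\qquad\int_{\T_d}f(\vu)^2d\vu=N.
$$

Denote the left hand side in the theorem by $J$. By~\eqref{eq:shift} and Lemma~\ref{lem:max}, whenever $f(\vu)\ne0$ we have
$$
|S_d((z(\vw),\vw,u_d);N)|\ll S^*(U_h\vu),\qquad h=1,\ldots,N.
$$
We integrate the $s(d)$-th power against $f$, change variables, and average over $h$. This gives
$$
J\ll\int_{\T_d}S^*(\vu)^{s(d)}g(\vu)d\vu,\qquad g=\frac1N\sum_{h=1}^Nf\circ U_h^{-1}.
$$

The function $f\circ U_h^{-1}$ is invariant under translation by real multiples of the coefficient vector of $(X-h)^d-(-h)^d$. So its Fourier coefficient at $(m_1,\ldots,m_d)\in\Z^d$ vanishes unless
$$
\sum_{j=1}^dm_j\binom dj(-h)^{d-j}=0.
$$
For a nonzero frequency this equation has at most $d-1$ solutions $h$. By the Parseval identity and the Cauchy inequality,
$$
\int_{\T_d}g(\vu)^2d\vu\le1+\frac{d-1}{N^2}\sum_{h=1}^N\int_{\T_d}f(U_h^{-1}\vu)^2d\vu=d.
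$$
Another application of the Cauchy inequality, together with~\eqref{eq:maxMVT}, now gives $J\le N^{s(d)/2+o(1)}$. \qed

\subsection{Proof of Corollary~\ref{cor:discr}}
We argue as in~\cite[Section~5.1]{ChSh2}. The Erd\H os--Tur\'an inequality~\cite[Theorem~1.21]{DrTi} gives
$$
\sup_{\vy\in\T_{d-1}}D_d((\vy,x);N)\ll1+\sum_{g=1}^N\frac1g\sup_{\vy\in\T_{d-1}}|S_d((\vy,gx);N)|.
$$
The maps $x\mapsto gx$ preserve Lebesgue measure on $\T_1$. Hence the result follows from Minkowski's inequality and Theorem~\ref{thm:leading}. \qed

\section{Comments and Open Questions}

\subsection{The threshold $N^{1/3}$}
In terms of $K=N^{1/2}/T$, Theorem~\ref{thm:level} lowers the number of intervals from $K^6$ to the optimal $K^4$ for $K\le N^{1/6-\delta}$. The same bound for all $K\le N^{1/4}$ would give Corollary~\ref{cor:fractal} for Lebesgue measure and Corollary~\ref{cor:dim} for all $s>1/4$.

The restriction comes from the last term in~\eqref{eq:final}, which arises twice. In~\eqref{eq:W0} we have discarded the condition on the differences $y_i-y_j$, and in~\eqref{eq:W1} the oscillation in the differences $x_i-x_j$. To extend the range by this method, one has to use the two coordinates together in both places.

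\subsection{Open questions}
It is natural to expect that Theorem~\ref{thm:leading} holds with $1/2$ in place of $1-1/d$. We do not know whether $1-1/d$ can be replaced by an absolute constant less than $1$.

We also ask whether the supremum in Theorem~\ref{thm:mixed} can be moved inside the last integration. This would give square root cancellation, uniformly in the linear coefficient, for almost all $(u_2,\ldots,u_d)$.

\end{document}
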